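# The mixing time of Bourgain's local random walk on SU(d)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain considered the random walk on $SU(d)$ that applies a random element of $SU(2)$ to a random pair of cyclically adjacent coordinates. The law $\eta$ of this element is only assumed to generate a dense subgroup. He proved that the walk equidistributes at scale $\varepsilon$ within $C(d\log\frac1\varepsilon)^C$ steps. We show that, for every such $\eta$, the mixing time has exact order $d^3\log(d/\varepsilon)$ whenever $\varepsilon\ge e^{-\sqrt d}$. No spectral gap, symmetry or Diophantine condition is assumed. For smaller $\varepsilon$, a further $O(d^2\log^3\frac1\varepsilon)$ steps suffice. When $\eta$ is Haar measure, the total variation mixing time has order $d^3\log d$. The main tools are a sharp entropy inequality on $SU(d)$ and a Green function estimate on $SU(3)$ that is uniform over all representations.

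## 1. Introduction

### 1.1 The walk

Let $G=SU(d)$, with Haar probability measure $m$. We use the bi-invariant Riemannian distance induced by the Hilbert–Schmidt norm $|\cdot|$, and write $B(x,\varepsilon)$ for its balls. For $i\in\mathbb Z/d\mathbb Z$, let $H_i$ be the copy of $SU(2)$ acting on the coordinates $(i,i+1)$.

Throughout, $\eta$ is a probability measure on $SU(2)$ whose support generates a dense subgroup, and $\eta_i$ is its copy on $H_i$. The walk is $X_n=g_n\cdots g_1$, where the $g_j$ are independent with law
$$\nu=\frac1d\sum_{i=1}^d\eta_i .$$
Put $Tf=\nu*f$. We measure equidistribution by the relative error on all balls of radius $\varepsilon$:
$$\Delta_\varepsilon(\mu)=\sup_{x\in G}\left|\frac{\mu(B(x,\varepsilon))}{m(B(x,\varepsilon))}-1\right|,\qquad t_{\rm mix}(\varepsilon)=\min\{n:\Delta_\varepsilon(\nu^{*n})\le\varepsilon\}.$$
The quantity $\Delta_\varepsilon(\nu^{*n})$ is nonincreasing in $n$. We write $W_1,W_2$ for the Wasserstein distances. Constants $c,C>0$ are absolute unless they carry subscripts.

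### 1.2 Previous results

Bourgain [Bo] proved that the walk gives an $\varepsilon$-approximation of Haar measure in time $C(d\log\frac1\varepsilon)^C$. He deduced this from a restricted spectral gap of size $d^{-C}\log^{-A}(1+\|f\|_{\rm Lip})$. The exponents are not specified. To our knowledge, these remained the best bounds uniform in $d$ for general $\eta$.

For fixed $d$, Varjú's theorem [V] gives time $O(\log^{2+2/d}\frac1\varepsilon)$, with unspecified dependence on $d$. Bourgain and Gamburd [BG] proved a spectral gap on $SU(2)$ for algebraic generators. Whether every $\eta$ has one is a well-known open problem.

More is known when the local rotations are Haar distributed.

- Kac's walk on $SO(d)$ uses all pairs of coordinates. After work of Diaconis and Saloff-Coste [DS1], Oliveira [O], and Pillai and Smith [PS1, PS2], its total variation mixing time was shown to have order $d^2$ in the preprints [L, J].
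- In the nearest-neighbour geometry, Shou, Iosue, Wang, Galitski and Gorshkov [S+, Theorem 1.3] study the parallel ("brickwall") version of the walk. They prove $W_2\le\varepsilon$ at depth $O(d^3\log^2 d\,\log(d/\varepsilon))$, that is, after $O(d^4\log^2 d\,\log(d/\varepsilon))$ rotations.

The question of Lubotzky recorded at the end of [Bo] was answered in [A+]. That solution uses specially constructed generators rather than the walk above.

### 1.3 New results

We say that $\eta$ *has a spectral gap* if some convolution power of $\eta$ has norm less than $1$ on the mean-zero functions in $L^2(SU(2))$.

**Theorem 1.** Let $d\ge4$ and $0<\varepsilon\le\frac12$.

**(a)** We have
$$c\,d^3\log\frac d\varepsilon\ \le\ t_{\rm mix}(\varepsilon)\ \le\ C_\eta\Big(d^3\log\frac d\varepsilon+d^2\log^3\frac1\varepsilon\Big).$$
In particular, $t_{\rm mix}(\varepsilon)\asymp_\eta d^3\log(d/\varepsilon)$ whenever $\varepsilon\ge e^{-\sqrt d}$.

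**(b)** For every integer $2\le b\le d$, one may replace $\log^3\frac1\varepsilon$ by $\log^{2+2/b}\frac1\varepsilon$ and $C_\eta$ by $C_{\eta,b}$. If $\eta$ has a spectral gap, the second term can be omitted.

**(c)** The same upper bounds hold for the time needed to reach $W_2(\nu^{*n},m)\le\varepsilon$. Conversely, for $d\ge d_0(\eta)$, even $W_1(\nu^{*n},m)\le\varepsilon$ requires $n\ge c_\eta d^3\log(d/\varepsilon)$.

We also sharpen Bourgain's restricted spectral gap. The losses from dimension and from frequency turn out to add rather than multiply.

**Theorem 2.** Let $d\ge4$, and let $f$ be Lipschitz with $\int f\,dm=0$ and $\|f\|_2=1$. Then
$$\|Tf\|_2\le1-\frac{c_\eta}{d^3+\log^2(2+\operatorname{Lip}f)}.$$
The order $d^3$ is optimal for every $\eta$.

For a closed subgroup $K\le G$ and a positive continuous function $\rho$, put
$$P_K\rho(x)=\int_K\rho(kx)\,dk,\qquad \operatorname{Ent}_K\rho=\int\rho\log\frac{\rho}{P_K\rho}\,dm .$$
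For $a\in\{0,1\}$, let $I_a=\{1\le i\le d-1: i\equiv a \bmod 2\}$. Let $K_a=\prod_{i\in I_a}H_i$, a product of commuting subgroups.

**Theorem 3.** For $d\ge3$ and every positive continuous $\rho$ on $G$,
$$\operatorname{Ent}_G\rho\le\sum_{i=1}^{d-1}i(d-i)\operatorname{Ent}_{H_i}\rho,\tag{1}$$
$$\operatorname{Ent}_G\rho\le\frac{d^2}4\big(\operatorname{Ent}_{K_0}\rho+\operatorname{Ent}_{K_1}\rho\big).\tag{2}$$
Inequality (1) becomes false if any one coefficient is decreased.

**Theorem 4.** Let $\eta$ be Haar measure and fix $\delta>0$. As $d\to\infty$,
$$\|\nu^{*n}-m\|_{TV}\to\begin{cases}1&\text{if } n\le(\frac1{4\pi^2}-\delta)\,d^3\log d,\\[2pt] 0&\text{if } n\ge(\frac56+\delta)\,d^3\log d.\end{cases}$$

As a by-product, we reduce the brickwall depth in [S+] to $O(d^2\log(d/\varepsilon))$; see Corollary 12.

We do not decide whether the second term in Theorem 1(a) is ever necessary, and Theorem 4 does not establish cutoff.

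### 1.4 Method

Theorem 3 follows from the chain rule for entropy along $SU(2)\subset SU(3)\subset\cdots$, in the spirit of the martingale method of Lu and Yau [LY], and from an inequality of Busemann–Straus type. For entropy factorization on spheres by a different method, see [CS]. By the duality of Carlen and Cordero-Erausquin [CC], (2) gives a Nash inequality, which we iterate in the usual way (cf. [DS2]).

Comparing $\eta$ with Haar measure one edge at a time would lose a factor $\log^2(d/\varepsilon)$. To avoid this, we show that for a function almost invariant under the walk, $H_i$-invariance passes from one edge to the next at bounded cost, at all frequencies (Proposition 8). The logarithmic loss then has to be paid at only one edge. Averaging over the choice of that edge divides the loss by $d$.

## 2. Notation and quoted results

Let $\tau_gf(x)=f(g^{-1}x)$. For a unitary representation $\pi$, write $\pi(\mu)=\int\pi(g)\,d\mu(g)$, so that $T=\tau(\nu)$. The operator in [Bo] corresponds to the image $\tilde\eta$ of $\eta$ under inversion, which satisfies the same hypothesis.

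We use the orthogonal projections
$$P_i=P_{H_i},\qquad Q_i=I-P_i,\qquad \Pi_a=P_{K_a}=\prod_{i\in I_a}P_i .$$
They make sense in every unitary representation. Unmarked norms $\|\cdot\|$ are Hilbert space norms or operator norms.

Let $\mathcal P_k$ be the space of polynomials on $G$ of degree at most $k$ in the matrix entries and their conjugates. It is invariant under left and right translations.

Put $\Phi(\rho)=\int\rho\log\rho$, so that $\operatorname{Ent}_K\rho=\Phi(\rho)-\Phi(P_K\rho)$. For a probability density $\sigma$ and a positive function $F$, Jensen's inequality gives
$$\int\sigma\log F\le\Phi(\sigma)+\log\int F.\tag{3}$$

The group $G$ has nonnegative Ricci curvature, dimension less than $d^2$, and diameter at most $2\pi\sqrt d$. Write $B_r=B(I,r)$. The Bishop–Gromov inequality gives
$$\frac{m(B_R)}{m(B_r)}\le\Big(\frac Rr\Big)^{d^2}\quad(r\le R),\qquad m(B_r)\ge\Big(\frac r{2\pi\sqrt d}\Big)^{d^2}\quad(r\le2\pi\sqrt d).\tag{4}$$

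Apart from textbook facts, we use three published results.

**(A) The sharp reversed Hardy–Littlewood–Sobolev inequality** (Dou and Zhu [DZ, Theorem 1.2], in bilinear form). Let $\lambda>0$ and $q=4/(4+\lambda)$. For continuous $F\ge0$ on $S^2$, with normalized surface measure and chordal distance,
$$\iint F(\xi)F(\xi')|\xi-\xi'|^\lambda\ \ge\ \Big(\iint|\xi-\xi'|^\lambda\Big)\Big(\int F^q\Big)^{2/q}.$$

**(B) Varjú's theorem** [V, Theorem 6 and Table 1]. Let $\mu$ be a probability measure on $SU(b)$ with $\|\pi(\mu)\|<1$ for every nontrivial irreducible $\pi$. Then the representation $\pi_v$ of highest weight $v\neq0$ satisfies
$$1-\|\pi_v(\mu)\|\ge c_\mu\log^{-(1+2/b)}(2+|v|).$$

**(C) Milnor's bound** [M], used only for Theorem 4. A subset of $\mathbb R^n$ defined by polynomial equations of degree at most $k$ has at most $k(2k-1)^{n-1}$ connected components.

## 3. The entropy inequality

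The next lemma is a complex version of the Busemann–Straus–Grinberg inequality for two-dimensional sections [BS, G]; see [SW] on the complex case. We derive it from (A) by the classical Blaschke–Petkantschin argument.

**Lemma 5.** Let $n\ge3$, and let $\alpha$ be a continuous probability density on the unit sphere of $\mathbb C^n$. Let $E$ be a uniformly random two-dimensional complex subspace, and let $\sigma_E$ be the uniform probability measure on its unit sphere. Then
$$\mathbb E\Big(\int\alpha^{2/n}\,d\sigma_E\Big)^n\le1.$$

*Proof.* A $U(n)$-invariant law on pairs of unit vectors $(x,y)$ is determined by the law of $z=\langle x,y\rangle$. For independent uniform vectors in $\mathbb C^n$, the variable $z$ has density $(n-1)(1-|z|^2)^{n-2}$ with respect to normalized area on the unit disc. In $\mathbb C^2$ it is uniform on the disc. Hence
$$1=\Big(\int\alpha\Big)^2=\mathbb E\iint\alpha(x)\alpha(y)\,(n-1)\big(1-|\langle x,y\rangle|^2\big)^{n-2}\,d\sigma_E(x)\,d\sigma_E(y).$$

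Fix $E$, and let $\xi,\xi'\in S^2$ be the images of $x,y$ under the Hopf map. Then $1-|\langle x,y\rangle|^2=|\xi-\xi'|^2/4$. Let $F(\xi)$ be the average of $\alpha$ over the fibre above $\xi$.

The kernel in the double integral has total mass one. By (A) with $\lambda=2n-4$ and $q=2/n$, that integral is at least $(\int F^{2/n})^n$. Finally, $\int F^{2/n}\ge\int\alpha^{2/n}d\sigma_E$ by concavity. ∎

**Proof of Theorem 3.** Let $G_n=SU(n)$ act on the first $n$ coordinates, with $G_0=G_1=\{I\}$. Put
$$\rho_n=P_{G_n}\rho,\qquad s_n=\Phi(\rho_{n-1})-\Phi(\rho_n),\qquad u_i=\operatorname{Ent}_{H_i}\rho_{i-1}.$$
Then $s_1=0$ and $\operatorname{Ent}_G\rho=\sum_{n=2}^ds_n$. We claim that
$$s_n\le s_{n-1}+(n-1)u_{n-1}\qquad(2\le n\le d).\tag{5}$$

For $n=2$ this is an equality. Let $n\ge3$, and let $\sigma$ be a positive continuous probability density on $G_n$. Define
$$\alpha=P_{G_{n-1}}\sigma,\qquad\beta=P_{n-1}\sigma,\qquad W=P_{n-1}(\alpha^{2/n}).$$
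The function $\alpha(g)$ depends only on the last row of $g\in SU(n)$. Thus $W(g)$ is the average of $\alpha^{2/n}$ over the unit sphere in the span of the last two rows. Lemma 5 gives $\int W^n\le1$, and (3) then gives
$$n\int\beta\log W\le\Phi(\beta).$$

Since $\beta$ and $W$ are $H_{n-1}$-invariant, the function $\beta\alpha^{2/n}/W$ has integral one. Applying (3) to it,
$$\Phi(\sigma)\ge\int\sigma\log\frac{\beta\alpha^{2/n}}W=\Phi(\beta)+\frac2n\Phi(\alpha)-\int\beta\log W.$$
The last two displays combine to give
$$2\Phi(\alpha)\le\Phi(\sigma)+(n-1)\big(\Phi(\sigma)-\Phi(\beta)\big).$$

For $x\in G$, apply this to $\sigma(g)=\rho_{n-2}(gx)/\rho_n(x)$, and integrate against $\rho_n(x)\,dm(x)$. The quantities $\Phi(\alpha)$, $\Phi(\sigma)$ and $\Phi(\sigma)-\Phi(\beta)$ integrate to $s_n$, $s_n+s_{n-1}$ and $u_{n-1}$ respectively. This proves (5). Summing twice,
$$\operatorname{Ent}_G\rho\le\sum_{n=2}^d\sum_{i<n}i\,u_i=\sum_{i=1}^{d-1}i(d-i)\,u_i.\tag{6}$$

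The group $G_{i-1}$ commutes with $H_i$. By joint convexity of $(x,y)\mapsto x\log(x/y)$, averaging over $G_{i-1}$ cannot increase $\operatorname{Ent}_{H_i}$. Therefore
$$u_i\le\operatorname{Ent}_{H_i}(P_L\rho)\quad\text{for every closed subgroup }L\le G_{i-1}.$$
Taking $L$ trivial gives (1). Taking $L=H_{i-2}H_{i-4}\cdots$ gives a telescoping sum, so that $\sum_{i\in I_a}u_i\le\operatorname{Ent}_{K_a}\rho$. Since $i(d-i)\le d^2/4$, (6) gives (2).

For sharpness, let $f(g)=\sum_j(j-\frac{d+1}2)|g_{j1}|^2$, which has mean zero. Then
$$Q_if=\tfrac12\big(|g_{i+1,1}|^2-|g_{i1}|^2\big)\ne0,\qquad\sum_ii(d-i)Q_if=f.$$
In general, $\operatorname{Ent}_K(1+tf)=\frac{t^2}2\|f-P_Kf\|^2+O(t^3)$. So the two sides of (1) agree to second order at $\rho=1+tf$, and every term on the right contributes. ∎

The same second-order expansion turns (2) into
$$\|v-P_Gv\|^2\le\frac{d^2}4\big(\|v-\Pi_0v\|^2+\|v-\Pi_1v\|^2\big).\tag{7}$$
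This holds in $L^2(G)$, and hence in every unitary representation by the Peter–Weyl theorem.

**Corollary 6.** Let $p=2-4/d^2$. For continuous $f\ge0$,
$$\|f\|_2^2-\|f\|_p^2\le\tfrac32\big(\|f-\Pi_0f\|_2^2+\|f-\Pi_1f\|_2^2\big).$$

*Proof.* By approximation we may assume $f>0$. Put $f_a=\Pi_af$, $Z=\int f_0f_1$ and $\rho=f_0f_1/Z$. Inequality (2) says that $\Phi(\Pi_0\rho)+\Phi(\Pi_1\rho)\le p\,\Phi(\rho)$. By (3),
$$\log Z=\sum_a\int(\Pi_a\rho)\log f_a-\Phi(\rho)\le\sum_a\Big(\frac1p\Phi(\Pi_a\rho)+\log\|f_a\|_p\Big)-\Phi(\rho)\le2\log\|f\|_p.$$
On the other hand, with $h_a=f-f_a$,
$$\|f\|_2^2-Z=\|h_0\|^2+\|h_1\|^2-\langle h_0,h_1\rangle\le\tfrac32\big(\|h_0\|^2+\|h_1\|^2\big).\qquad∎$$

## 4. From Haar measure to an arbitrary $\eta$

### 4.1 Symmetrization

Define a probability measure on $SU(2)$ by
$$\zeta=\sum_{r\ge1}2^{-r}\,\tilde\eta^{*r}*\eta^{*r},$$
and let $\zeta_i$ be its copy on $H_i$. In every unitary representation, $0\le\pi(\zeta)\le I$. Put
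$$\mathcal D_i(v)=\langle v,(I-\pi(\zeta_i))v\rangle=\frac12\int\|v-\pi(g)v\|^2\,d\zeta_i(g),\qquad\mathcal D=\sum_{i=1}^{d-1}\mathcal D_i .$$

**Lemma 7.** The support of $\zeta$ generates a dense subgroup of $SU(2)$. Moreover, for $d\ge4$ and $f\in L^2(G)$,
$$\mathcal D(f)\le96\,d\,\big(\|f\|^2-\|Tf\|^2\big).$$

*Proof.* Let $S=\operatorname{supp}\eta$, and let $L$ be the closed subgroup generated by the sets $S^{-r}S^r$, $r\ge1$. The set $\{g:g^{-1}Lg\subset L\}$ is a closed subsemigroup containing $S$. A closed subsemigroup of a compact group is a subgroup, so this set is all of $SU(2)$ and $L$ is normal. If $L\subset\{\pm I\}$, then $S\subset\{\pm s\}$ for some $s$, contradicting density. Hence $L=SU(2)$.

Now put $E_{ij}=\frac12\iint\|\tau_xf-\tau_hf\|^2\,d\eta_i(x)\,d\eta_j(h)$. Then
$$\|f\|^2-\|Tf\|^2=d^{-2}\sum_{i,j}E_{ij}.$$
Suppose that $\{i,i+1\}$ and $\{j,j+1\}$ are disjoint. Take independent $x_1,\dots,x_r,y_1,\dots,y_r$ with law $\eta_i$, and an independent $h$ with law $\eta_j$. Since $h$ commutes with the other elements,
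$$y_1^{-1}\cdots y_r^{-1}x_1\cdots x_r=(y_1^{-1}h)\cdots(y_r^{-1}h)(h^{-1}x_1)\cdots(h^{-1}x_r).$$
Each of the $2r$ factors $g$ on the right satisfies $\frac12\mathbb E\|f-\tau_gf\|^2=E_{ij}$. The triangle and Cauchy–Schwarz inequalities give
$$\mathcal D_i(f)\le\sum_r2^{-r}(2r)^2E_{ij}=24E_{ij}.$$
For each $i$ there are $d-3\ge d/4$ admissible $j$. Average over them and sum over $i$. ∎

By Lemma 7, (B) applies to $\zeta$. So if all $H_i$-irreducible components of a representation have dimension at most $k+1$, then
$$\|Q_iv\|^2\le C_\eta\log^2(2+k)\,\mathcal D_i(v).\tag{8}$$

Let $\Lambda(k)$ be the least constant such that
$$\sum_{i=1}^{d-1}\|Q_if\|^2\le\Lambda(k)\,\mathcal D(f)\qquad(f\in\mathcal P_k).$$
Then
$$\Lambda(k)\le C_{\eta,b}\log^{1+2/b}(2+k)\quad(2\le b\le d),\qquad\Lambda(k)\le C_\eta\ \text{ if $\eta$ has a spectral gap.}\tag{9}$$

To prove the first bound, place the edge $(i,i+1)$ in an interval of $b$ coordinates inside $\{1,\dots,d\}$. Apply (B) to the average of the $b-1$ measures $\zeta_j$ belonging to that interval. This measure acts by positive operators and generates a dense subgroup of the corresponding $SU(b)$. The highest weights of this $SU(b)$ in $\mathcal P_k$ have size $O_b(k)$, and $Q_i\le I-P_{SU(b)}$. On summing over $i$, each $\mathcal D_j$ is used at most $2b$ times.

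The second bound holds because a spectral gap for $\eta$ gives one for $\zeta$.

### 4.2 An estimate without loss at high frequency

**Proposition 8.** In every unitary representation of $SU(3)$,
$$\|(P_1-P_2)v\|^2\le C_\eta\big(\mathcal D_1(v)+\mathcal D_2(v)\big).$$

*Proof.* Let $\mu=\frac12(\zeta_1+\zeta_2)$, and let $Y_t$ have law $\mu^{*t}$. Suppose that the $H_1$- and $H_2$-irreducible components of a representation $\pi$ have dimension at most $k+1$. Then (7) with $d=3$, together with (8) and $\pi(\mu)\ge0$, gives
$$\|\pi(\mu)^t-P_{SU(3)}\|\le\exp\big(-c_\eta t/\log^2(2+k)\big).\tag{10}$$

*Step 1: an escape estimate.* Put $s(g)=1-|g_{33}|^2$. The function $|g_{33}|^{2k}$ is the matrix coefficient of the unit vector $e_3^{\otimes k}\otimes\bar e_3^{\otimes k}$. Its Haar mean is $2/((k+1)(k+2))$, and it is at least $\frac12$ where $s(g)\le1/(2k)$. Taking $k=t^2$, Markov's inequality and (10) give
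$$p_t:=\mathbb P\Big(s(Y_t)\le\frac1{2t^2}\Big)\le\frac4{t^4}+2\exp\Big(-\frac{c_\eta t}{\log^2(2+2t^2)}\Big).$$
In particular, $\sum_{t\ge1}p_t\le C_\eta$.

*Step 2: decay of spherical functions.* Let $\pi$ be a nontrivial irreducible representation of $SU(3)$, of dimension $D$. Its $H_1$-fixed space is one-dimensional. Indeed, in the multiplicity-free branching from $U(3)$ to $U(2)$, exactly one interlacing weight has two equal entries.

Let $w$ be a unit vector in this space, and put $\varphi(g)=\langle w,\pi(g)w\rangle$. This function is $H_1$-bi-invariant, so $\varphi(g)=\varphi_0(g_{33})$ for a function $\varphi_0$ on the unit disc. With $dA$ denoting normalized area, Schur orthogonality reads
$$\int|\varphi_0(z)|^2\,2(1-|z|^2)\,dA(z)=\frac1D.$$
Split the disc at $1-|z|^2=D^{-1/3}$. Using $|\varphi_0|\le1$ on the outer part and Cauchy–Schwarz on the inner part, we get $\int|\varphi_0|\,dA\le2D^{-1/3}$.

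Since $P_1$ is the projection onto $\mathbb Cw$,
$$|\varphi(g)|^2=\langle\pi(g)w,P_1\pi(g)w\rangle=\int_{H_1}\varphi(g^{-1}hg)\,dh.$$
For Haar distributed $h\in H_1$, the entry $(g^{-1}hg)_{33}=\langle ge_3,hge_3\rangle$ is uniform on the disc with centre $|g_{33}|^2$ and radius $s(g)$. Hence $|\varphi(g)|^2\le s(g)^{-2}\int|\varphi_0|\,dA$, and so
$$|\varphi(g)|\le2D^{-1/6}/s(g).$$

*Step 3: the Green function.* Put $R=\pi(\mu)$. For $t\ge1$, Steps 1 and 2 give
$$\langle w,R^tw\rangle=\mathbb E\,\varphi(Y_t)\le4t^2D^{-1/6}+p_t.$$
Use this for $t\le D^{1/18}$. For larger $t$, use (10) with $k=D<t^{18}$. We obtain
$$\langle w,(I-R)^{-1}w\rangle=\sum_{t\ge0}\langle w,R^tw\rangle\le5+\sum_{t\ge1}p_t+\sum_{t\ge1}e^{-c_\eta t/\log^2(2+t^{18})}\le C_\eta .$$
This bound does not depend on $\pi$. By Cauchy–Schwarz,
$$\|P_1v\|^2=|\langle w,v\rangle|^2\le\langle w,(I-R)^{-1}w\rangle\,\langle v,(I-R)v\rangle\le C_\eta\big(\mathcal D_1(v)+\mathcal D_2(v)\big).$$

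The same argument, with $g_{11}$ in place of $g_{33}$, bounds $\|P_2v\|^2$. This proves the proposition for nontrivial irreducible representations. In the trivial representation $P_1=P_2$. The general case follows by orthogonal decomposition. ∎

### 4.3 Propagation along the chain

**Proposition 9.** Let $d\ge4$ and $f\in\mathcal P_k$. Put $p=2-4/d^2$ and $\mathcal E(f)=\|f\|^2-\|Tf\|^2$. Then
$$\|f\|_2^2-\|f\|_p^2\le C_\eta\big(d+\Lambda(k)\big)\,\mathcal E(f)\qquad\text{if }f\ge0,\tag{11}$$
$$\|f\|_2^2\le C_\eta\big(d^3+\Lambda(k)\big)\,\mathcal E(f)\qquad\text{if }\textstyle\int f=0.\tag{12}$$

*Proof.* Apply Proposition 8 to each triple of consecutive coordinates and sum. This gives
$$\sum_{j=1}^{d-2}\|(P_j-P_{j+1})f\|^2\le C_\eta\mathcal D(f).\tag{13}$$

The projections $P_j$ with $j\in I_a$ commute. For each $i\in I_a$ we have
$$P_i-\Pi_a\le\sum_{j:\ j,\,j+2\in I_a}(P_j-P_{j+2})^2 .$$
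To check this, restrict to a joint eigenspace. If the left side equals $1$ there, then the eigenvalues of the $P_j$ include both $1$ and $0$, so two consecutive ones differ.

Since $P_i-\Pi_a$ is a projection, (13) now gives
$$\|(P_i-\Pi_a)f\|^2\le C_\eta\mathcal D(f)\qquad(i\in I_a).\tag{14}$$
We have $\|f-\Pi_af\|^2=\|Q_if\|^2+\|(P_i-\Pi_a)f\|^2$ for every $i\in I_a$. Average over $i$, using $|I_a|\ge d/4$, to get
$$\|f-\Pi_af\|^2\le\Big(C_\eta+\frac{4\Lambda(k)}d\Big)\mathcal D(f).\tag{15}$$
Corollary 6, (15) and Lemma 7 prove (11).

Next, write $\Pi_0-\Pi_1=(\Pi_0-P_2)+(P_2-P_1)+(P_1-\Pi_1)$. By (13) and (14), $\|(\Pi_0-\Pi_1)f\|^2\le C_\eta\mathcal D(f)$. If $\int f=0$, then (7) applied to $\Pi_0f$ gives
$$\|\Pi_0f\|^2\le\frac{d^2}4\|(I-\Pi_1)(\Pi_0-\Pi_1)f\|^2\le C_\eta d^2\,\mathcal D(f).$$
Add (15) with $a=0$ and apply Lemma 7. This proves (12). ∎

## 5. The upper bounds

In this section $d\ge4$ and $0<\varepsilon\le\frac12$. Set
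$$r=\frac{\varepsilon^2}{100d^2},\qquad k=\lceil(d/\varepsilon)^{C_0}\rceil,$$
where $C_0$ is a sufficiently large absolute constant.

**Lemma 10.** There is a conjugation-invariant probability density $\psi\in\mathcal P_k$ such that
$$\psi\le2(5k)^{d^2},\qquad\xi:=\int_{G\setminus B_r}\psi\,dm\le\frac{\varepsilon\,m(B_\varepsilon)}{100d}.$$

*Proof.* Let
$$w(g)=\frac12\Big(1+\frac{\operatorname{Re}\operatorname{tr}g}d\Big)=1-\frac{|g-I|^2}{4d}\in[0,1],\qquad\psi=\frac{w^k}{\int w^k}.$$
On the ball of radius $\sqrt{2d/k}$ about $I$ we have $w^k\ge\frac12$. So (4) gives $\int w^k\ge\frac12(5k)^{-d^2}$, which is the first bound.

Suppose $|g-I|<r/2$. Then the eigenangles $\theta_j\in[-\pi,\pi]$ of $g$ satisfy $\sum\theta_j^2<r^2$. Their sum lies in $2\pi\mathbb Z$ and has absolute value less than $r\sqrt d<2\pi$, so it vanishes. Hence $g\in B_r$. It follows that
$$\xi\le2(5k)^{d^2}e^{-kr^2/(16d)}.$$
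By (4), and since $d/\varepsilon\ge8$, this gives the second bound when $C_0$ is large. ∎

**Proposition 11.** Let $\mu$ be a probability measure on $G$, let $N\ge1$, and put $p=2-4/d^2$. Suppose that
$$\|f\|_2^2-\|f\|_p^2\le N\big(\|f\|_2^2-\|\mu*f\|_2^2\big)$$
for all nonnegative $f\in\mathcal P_k$. Then $\Delta_\varepsilon(\mu^{*n})\le\varepsilon$ for all $n\ge CNd^2\log(d/\varepsilon)$.

*Proof.* Put $f_n=\mu^{*n}*\psi\in\mathcal P_k$, $x_n=\|f_n\|_2^2\ge1$ and $\theta=2/d^2$. We have $\|f_n\|_1=1$ and $2/p-1\ge\theta$, so Hölder's inequality gives $\|f_n\|_p^2\le x_n^{1-\theta}$. The hypothesis therefore yields
$$x_{n+1}\le x_n\Big(1-\frac{1-x_n^{-\theta}}N\Big).$$
Raise this to the power $\theta$ and use $(1-y)^\theta\le1-\theta y$:
$$x_{n+1}^\theta-1\le\Big(1-\frac\theta N\Big)(x_n^\theta-1).$$
By Lemma 10, $x_0^\theta\le\|\psi\|_\infty^\theta\le50k^2$. So for $n\ge CNd^2\log(d/\varepsilon)$ we have $x_n^\theta-1\le\theta\varepsilon/8$, and hence $x_n\le e^{\varepsilon/8}\le1+\varepsilon/4$.

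Since $\psi$ is conjugation-invariant, $\mu^{*2n}*\psi*\psi=f_n*f_n$. By Cauchy–Schwarz,
$$\|\mu^{*2n}*\psi*\psi-1\|_\infty\le\|f_n-1\|_2^2=x_n-1\le\varepsilon/4.$$
The density $\psi*\psi$ has mass at most $2\xi$ outside $B_{2r}$. Therefore, for every $x$,
$$\Big(1-\frac\varepsilon4\Big)m(B_{\varepsilon-2r})-2\xi\ \le\ \mu^{*2n}(B(x,\varepsilon))\ \le\ \Big(1+\frac\varepsilon4\Big)m(B_{\varepsilon+2r})+2\xi.$$
By (4), $m(B_{\varepsilon+2r})\le e^{\varepsilon/50}m(B_\varepsilon)$ and $m(B_{\varepsilon-2r})\ge(1-\varepsilon/50)m(B_\varepsilon)$. Thus $\Delta_\varepsilon(\mu^{*2n})\le\varepsilon$. Monotonicity in $n$ finishes the proof. ∎

**Proof of the upper bounds in Theorem 1.** Inequality (11) and Proposition 11 give
$$t_{\rm mix}(\varepsilon)\le C_\eta\,d^2\big(d+\Lambda(k)\big)\log(d/\varepsilon).$$
Insert (9), and note that $\log k\le C\log(d/\varepsilon)$ and
$$\log^{2+2/b}(d/\varepsilon)\le C\big(d\log d+\log^{2+2/b}(1/\varepsilon)\big).$$
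This proves (b). The case $b=2$ is the upper bound in (a).

If $\Delta_\delta(\mu)\le\delta$, then the convolution of $\mu$ with the uniform measure on $B_\delta$ has density within $\delta$ of $1$. Hence
$$W_2(\mu,m)\le\delta+2\pi\sqrt{d\delta}.\tag{16}$$
Taking $\delta=\varepsilon^2/(200d)$ proves the upper bounds in (c). ∎

**Proof of Theorem 2.** Use Lemma 10 with $\varepsilon=1/(2+\operatorname{Lip}f)$. Then $f*\psi\in\mathcal P_k$, and
$$\|f-f*\psi\|_\infty\le(r+2\pi\sqrt d\,\xi)\operatorname{Lip}f\le\tfrac12 .$$
So the orthogonal projection $f'$ of $f$ onto $\mathcal P_k$ has $\|f'\|^2\ge\frac34$. It also has mean zero. The contraction $T$ preserves both $\mathcal P_k$ and its orthogonal complement. By (12) and (9),
$$1-\|Tf\|^2\ge\mathcal E(f')\ge\frac{c_\eta}{d^3+\log^2(d/\varepsilon)}.$$
This implies the stated bound.

For optimality, take $f(g)=\sum_j\cos(2\pi j/d)\,|g_{j1}|^2$. The operator $P_i$ replaces $|g_{i1}|^2$ and $|g_{i+1,1}|^2$ by their mean. Hence
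$$\frac1d\sum_{i=1}^dQ_if=\gamma f,\qquad\gamma=\frac{1-\cos(2\pi/d)}d=\frac{2\pi^2}{d^3}+O(d^{-5}).\tag{17}$$
Since $\operatorname{Re}\langle f,(I-\tau(\eta_i))f\rangle\le2\|Q_if\|^2$, we get $\|Tf\|\ge(1-2\gamma)\|f\|$. Finally, $\int f=0$, $\|f\|^2=1/(2d+2)$ and $\operatorname{Lip}f\le2$. So $f/\|f\|$ has Lipschitz constant $O(\sqrt d)$. ∎

**Corollary 12.** Let $\mu=m_{K_0}*m_{K_1}$, where $m_{K_a}$ is Haar measure on $K_a$. For $n\ge Cd^2\log(d/\varepsilon)$, both $\Delta_\varepsilon(\mu^{*n})$ and $W_2(\mu^{*n},m)$ are at most $\varepsilon$. The $W_2$ bound also holds for the brickwall circuit on $U(d)$ of [S+].

*Proof.* Put $\mathcal E'=\|f\|^2-\|\Pi_0\Pi_1f\|^2$. By Pythagoras,
$$\mathcal E'=\|f-\Pi_1f\|^2+\|\Pi_1f-\Pi_0\Pi_1f\|^2.$$
Hence $\|f-\Pi_1f\|^2\le\mathcal E'$ and $\|f-\Pi_0f\|^2\le\|f-\Pi_0\Pi_1f\|^2\le2\mathcal E'$. By Corollary 6, Proposition 11 applies with $N=5$. Then use (16).

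The layers in [S+] consist of Haar distributed $U(2)$ and $U(1)$ blocks. Each layer is therefore a Haar element of $K_a$ multiplied by an independent uniform diagonal unitary. Diagonal unitaries normalize $K_0$ and $K_1$. So the circuit has the law of $\Theta X$, where $X\sim\mu^{*n}$ and $\Theta$ is an independent uniform diagonal unitary. Multiplication by $\Theta$ does not increase $W_2$, and it sends $m$ to Haar measure on $U(d)$. ∎

## 6. The lower bounds in Theorem 1

**Part (a).** Let $a=\lfloor d/2\rfloor$ and $q=\lfloor d/4\rfloor$. Let $L$ be the block-diagonal subgroup with blocks of sizes $a$ and $d-a$, and let $L^\varepsilon$ be its $\varepsilon$-neighbourhood.

If the walk never uses $H_a$ or $H_d$, it stays in $L$. Thus $\nu^{*n}(L)\ge(1-2/d)^n\ge e^{-3n/d}$. If $\Delta_\varepsilon(\nu^{*n})\le\frac12$, then integrating $\nu^{*n}(B(x,\varepsilon))$ over $x\in L^\varepsilon$ gives
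$$e^{-3n/d}\le\nu^{*n}(L)\le\tfrac32\,m(L^\varepsilon).\tag{18}$$

To bound $m(L^\varepsilon)$, reveal the first $q$ columns of a Haar matrix in order. Before revealing column $j$, choose a $q$-dimensional subspace of $\operatorname{span}(e_{a+1},\dots,e_d)$ orthogonal to the previous columns. Let $y_j$ be the squared length of the projection of column $j$ onto this subspace.

Conditionally on the previous columns, $y_j$ has law $\mathrm{Beta}(q,d-j+1-q)$, whose density is at most $d^qy^{q-1}/(q-1)!$. On $L^\varepsilon$ we have $\sum_jy_j\le\varepsilon^2$. Dirichlet's integral gives
$$m(L^\varepsilon)\le\frac{(d\varepsilon^2)^{q^2}}{(q^2)!}\le\Big(\frac{C\varepsilon^2}d\Big)^{q^2}.$$
With (18), this gives $n\ge cd^3\log(d/\varepsilon)$ once $d/\varepsilon$ exceeds an absolute constant. In the remaining bounded range, it suffices to note that $t_{\rm mix}(\varepsilon)\ge1$. ∎

**Part (c).** On $d\times d$ complex matrices, put
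$$A_iY=\int gYg^{-1}\,d\eta_i(g),\qquad M=\sum_{i=1}^d(I-A_i).$$
Let $\omega=e^{2\pi\mathrm i/d}$ and $Z=\operatorname{diag}(\omega^j)$, and let $S$ be the cyclic shift $e_j\mapsto e_{j+1}$. The operator $M$ commutes with conjugation by $S$. It therefore preserves
$$V=\{Y:SYS^{-1}=\omega^{-1}Y\}=\mathbb CZ\oplus V',$$
where $V'$ consists of the elements of $V$ with zero diagonal. Write $M_{00},M_{01},M_{10},M_{11}$ for the blocks of $M$ in this orthogonal decomposition.

Under conjugation by $H_i$, only irreducible representations of dimension at most $3$ occur. By the density hypothesis,
$$\operatorname{Re}\langle Y,(I-A_i)Y\rangle=\tfrac12\int|gYg^{-1}-Y|^2\,d\eta_i(g)\ge c_\eta|Q_iY|^2 .$$
If $Y$ has zero diagonal, then row $i$ of $P_iY$ vanishes. Summing over $i$ gives $\operatorname{Re}M_{11}\ge c_\eta$.

The matrix $Q_iZ$ is supported in the $2\times2$ block $\{i,i+1\}$ and has norm $O(1/d)$. The same is then true of $(I-A_i)Z$ and $(I-A_i^*)Z$, and $\langle Z,(I-A_i)Z\rangle=O(d^{-2})$. Since $|Z|^2=d$, we obtain
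$$|M_{00}|\le Cd^{-2},\qquad\|M_{01}\|,\ \|M_{10}\|\le Cd^{-1}.$$

Consequently the continuous map $z\mapsto M_{00}-M_{01}(M_{11}-z)^{-1}M_{10}$ sends the disc $|z|\le c_\eta/2$ into the disc $|z|\le C_\eta d^{-2}$. For large $d$ it has a fixed point $z$, by Brouwer's theorem. The matrix
$$Y=Z-(M_{11}-z)^{-1}M_{10}Z$$
then satisfies $MY=zY$, $\operatorname{tr}(Z^*Y)=d$ and $|Y|\le2\sqrt d$.

The function $F(g)=\operatorname{tr}(Z^*gYg^{-1})$ has Haar mean zero and Lipschitz constant at most $4\sqrt d$. Also $\mathbb EF(X_n)=d(1-z/d)^n$. Hence
$$W_1(\nu^{*n},m)\ge\tfrac14\sqrt d\;e^{-C_\eta n/d^3}.$$
This proves the lower bound in (c) and completes the proof of Theorem 1. ∎

## 7. Total variation: proof of Theorem 4

In this section $\eta$ is Haar measure, so $T=\frac1d\sum_{i=1}^dP_i$.

Average (1) over the $d$ cyclic relabellings of the coordinates. This gives $\operatorname{Ent}_G\rho\le\frac{d^2-1}6\sum_{i=1}^d\operatorname{Ent}_{H_i}\rho$. By convexity of $\Phi$, every positive continuous probability density satisfies
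$$\Phi(T\rho)\le(1-6d^{-3})\,\Phi(\rho).\tag{19}$$
This extends to all densities of finite entropy: convolve on the right with the heat kernel, which does not increase $\Phi$, and use lower semicontinuity.

It remains to reach finite entropy. We use a Jacobian estimate, as is customary for Kac's walk (cf. [PS1]). Because of (19), a crude one is enough.

**Lemma 13.** With probability at least $1-2d^{-2}$ over the first $d^3$ edges chosen by the walk, the conditional law of $X_{d^3}$ has a density $\rho$ with $\Phi(\rho)\le Cd^5$.

*Proof.* We first show that, for a polynomial $F$ of degree at most $\ell$ on $SU(2)=S^3$,
$$\int\log|F|\ge\log\max|F|-3\ell.\tag{20}$$
Normalize so that $\max|F|=1$. On each great circle through a maximum point, $|F|=|P(e^{\mathrm i\theta})|$ for a polynomial $P$ of degree at most $2\ell$. Factoring $P$ and using Jensen's formula gives $\frac1{2\pi}\int_0^{2\pi}\log|F|\,d\theta\ge-2\ell\log2$. Haar measure is an average over these circles, with weight $2\sin^2\theta\le2$. Since $\log|F|\le0$ and $4\log2<3$, (20) follows.

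*The good edge sequences.* Consider the word $(1)(2,1)\cdots(d-1,\dots,1)$, of length $\binom d2$. The corresponding adjacent transpositions exchange every pair of labels exactly once. The waiting time for this word to appear as a subsequence of the chosen edges is a sum of $\binom d2$ independent geometric variables of mean $d$. By Chebyshev's inequality, it is at most $d^3$ with probability at least $1-2d^{-2}$.

Fix such an edge sequence and repeat each of its letters three times, obtaining $i_1,\dots,i_N$ with $N=3d^3$. The repetition does not change the conditional law, since Haar measure on $H_i$ is idempotent. For $h\in\prod_sH_{i_s}$, put $x_s(h)=h_s\cdots h_1$. The conditional law is that of $x_N(h)$ for Haar distributed $h$.

*A nonzero Jacobian.* Define $h^0$ by placing a signed transposition at the first copy of each letter of the distinguished subsequence, and the identity everywhere else. Each coordinate copy of $\mathfrak{su}(2)$ then equals $x_s(h^0)^{-1}\operatorname{Lie}(H_{i_s})\,x_s(h^0)$ for at least three values of $s$.

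Let $D=d^2-1$. We can therefore choose distinct indices $s_1,\dots,s_D$ and elements $Y_l\in\operatorname{Lie}(H_{i_{s_l}})$ such that, at $h=h^0$, the matrices $x_{s_l}^{-1}Y_lx_{s_l}$ form the basis
$$E_{ab}-E_{ba},\qquad\mathrm i(E_{ab}+E_{ba})\quad(a<b),\qquad\mathrm i(E_{aa}-E_{a+1,a+1})\quad(a<d)$$
of $\mathfrak{su}(d)$. Here $E_{ab}$ denotes a matrix unit.

Let $J(h)$ be the determinant of the $D$ vectors $x_{s_l}(h)^{-1}Y_lx_{s_l}(h)$ in an orthonormal basis. Then $|J(h^0)|\ge1$, and $J$ has degree at most $2D$ in each $h_s$. Applying (20) to one variable at a time gives
$$\mathbb E\log|J(h)|\ge-6DN.\tag{21}$$

*The entropy bound.* Let $t$ be uniform in $(\mathbb R/2\pi\mathbb Z)^D$ and independent of $h$. Define $h(t)$ by replacing each $h_{s_l}$ with $e^{t_lY_l}h_{s_l}$. Then $h(t)$ is again Haar distributed. The map $\Psi_h(t)=x_N(h(t))$ has Jacobian $|J(h(t))|$, which is almost surely nonzero by (21).

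The entries of $e^{t_lY_l}$ are affine in $(\cos t_l,\sin t_l)$. So each fibre of $\Psi_h$ is an algebraic subset of $\mathbb R^{2D}$ defined by equations of degree at most $D$. Regular points are isolated in their fibre. By (C), each fibre contains at most $B=(2D)^{2D}$ of them.

By the area formula, for almost every $h$ the law of $\Psi_h(t)$ has density
$$\rho_h(x)=\kappa\sum_{t\in\Psi_h^{-1}(x)\text{ regular}}|J(h(t))|^{-1},\qquad\kappa=\frac{\operatorname{vol}G}{(2\pi)^D}\le(2\sqrt d)^D.$$
The bound on $\kappa$ follows from Bishop's volume comparison. For a sum of at most $B$ positive terms, convexity gives $(\sum a_j)\log\sum a_j\le\sum a_j\log(Ba_j)$. Hence
$$\Phi(\rho_h)\le\log(B\kappa)-\mathbb E_t\log|J(h(t))|.$$
Since $\rho=\mathbb E_h\rho_h$, convexity and (21) give $\Phi(\rho)\le\log(B\kappa)+6DN\le Cd^5$. ∎

**Upper bound.** Lemma 13, (19) and Pinsker's inequality give
$$\|\nu^{*(d^3+n)}-m\|_{TV}\le2d^{-2}+Cd^{5/2}e^{-3n/d^3}.$$
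The right side tends to zero when $d^3+n\ge(\frac56+\delta)d^3\log d$.

**Lower bound.** We use Wilson's method [W]. Let
$$F(g)=\sum_{j,l}\cos\frac{2\pi(j-l)}d\,|g_{jl}|^2.$$
Then $F(I)=d$ and $\int F\,dm=0$. As in (17), $TF=(1-\gamma)F$.

A step in $H_i$ preserves $|g_{il}|^2+|g_{i+1,l}|^2$ for every $l$, and rows have unit length. So one step changes $F$ by at most $4\pi/d$. Therefore
$$\operatorname{Var}F(X_{n+1})\le(1-\gamma)^2\operatorname{Var}F(X_n)+16\pi^2d^{-2}.$$
It follows that $\operatorname{Var}F(X_n)\le16\pi^2/(\gamma d^2)=O(d)$ for all $n$. The same recursion for the stationary walk gives $\operatorname{Var}_mF=O(d)$.

For $n\le(\frac1{4\pi^2}-\delta)d^3\log d$, we have
$$\mathbb EF(X_n)=d(1-\gamma)^n\ge(1-o(1))\,d^{1/2+2\pi^2\delta}.$$
By Chebyshev's inequality, the event $\{F\ge d^{1/2+\pi^2\delta}\}$ has probability tending to $1$ under $\nu^{*n}$ and to $0$ under $m$. ∎
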